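\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\cL}{\mathcal{L}}

\title{Short sums of modular inverses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for every sufficiently large prime $p$, each residue modulo $p$ is a sum of at most $\eps^{-1-o(1)}$ inverses of distinct positive integers up to $p^{\eps}$. This determines the exponent in a problem of Erd\H{o}s and Graham, for which the previous bound was Glibichuk's $O(\eps^{-2})$.

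The main tool is an entropy growth theorem for random walks on $\FF_p$ whose steps are invariant under rational dilations.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $p$ be a prime, and write $1/x$ for the inverse of $x$ modulo $p$. For $0<\eps<1$, let $k(\eps)$ be the least $k$ such that, for every sufficiently large $p$, every integer $h$ satisfies a congruence
\[
h\equiv \frac1{x_1}+\dots+\frac1{x_m}\pmod p,\qquad m\le k,\qquad 1\le x_1<\dots<x_m\le p^{\eps}.
\]
Thus $k(\eps)$ measures how efficient the inverses of a short initial interval are as an additive basis of $\FF_p$. Erd\H{o}s and Graham \cite{EG} asked whether a bounded number of terms always suffices. Here we find the rate at which $k(\eps)$ grows as $\eps\to0$.

\begin{theorem}\label{thm:main}
For every $\alpha>0$ there is a constant $C_\alpha$ such that, for all $0<\eps<1$,
\[
k(\eps)\le C_\alpha\,\eps^{-1-\alpha}.
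\]
\end{theorem}

The exponent $1$ is best possible. There are only $O_k(p^{k\eps})$ sums with at most $k$ terms, so $k(\eps)\ge 1/\eps$. Hence $k(\eps)=\eps^{-1-o(1)}$ as $\eps\to0$.

The finiteness of $k(\eps)$ was proved by Shparlinski \cite{Shp}, who obtained $k(\eps)\ll\eps^{-3}$ from Karatsuba's estimates for short Kloosterman sums \cite{Kar}. Croot \cite{Croot} later proved the analogous finiteness result for reciprocal powers. As far as we know, the best bound before the present paper was the following result from 2006.

\begin{theorem}[Glibichuk \cite{Gli}]\label{thm:gli}
We have $k(\eps)\le 8\bigl(\lfloor 1/\eps+1/2\rfloor+1\bigr)^2$.
\end{theorem}

The square has a simple origin. Sums of about $1/(2\eps)$ inverses of primes up to $p^\eps$ are distinct modulo $p$, because a congruence between two of them becomes an equality once denominators are cleared. This yields roughly $\sqrt p$ residues and then stops working; the energy estimates of Bourgain and Garaev \cite{BG} reach the same threshold. Glibichuk covers $\FF_p$ by multiplying such sums together, which squares the number of terms. To prove Theorem \ref{thm:main}, we have to show that addition alone remains efficient beyond $\sqrt p$.

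\subsection*{Proof overview}

We follow the entropy of a sum of independent random inverses, measured in units of $\log p$. An approximate subgroup, such as a long progression, can stop this entropy from growing. The first half of the proof shows that nothing else can, provided that the steps are invariant under multiplication by fixed rationals. Inverses can be given this invariance at negligible cost, since $1/(\nu x)$ is again the inverse of a small integer when $\nu=p^{o(1)}$.

After setting up the language in Section \ref{sec:entropy}, we place independent copies of a random variable on the vertices of a cube and study the sums over its facets. This produces approximate subgroups even when the doubling is only slightly less than maximal (Section \ref{sec:cube}). In Section \ref{sec:growth} we deduce a growth theorem with a nearly linear bound. The framework is the entropy method of Gowers, Green, Manners and Tao \cite{GGMT,GGMT2}, from which we take the fibring inequality and the strategy of repeatedly decreasing the doubling. The idea of using fibring to reach nearly maximal doubling is borrowed from recent work of Cohen in $\FF_2^n$. We prove the versions that we need.

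The second half shows that inverses do not concentrate on the cosets of an approximate subgroup $G$ (Section \ref{sec:escape}). We adapt an argument of Flanders \cite{Fla} on spaces of matrices of bounded rank: for a typical small integer $a$, all small multiples of $G\cap a^{-1}G$ essentially lie in $G+aG$. On the other hand, small multiples of boundedly many differences $1/q-1/q_0$ already add up to the whole field. So either $G+aG$ is almost everything, or $G\cap a^{-1}G$ separates the inverses of primes. We iterate this alternative, and put the two halves together in Section \ref{sec:proof}.

\subsection*{Notation}
We write $[N]=\{1,\dots,N\}$. The notation $f\ll g$ means $f\le Cg$, where $C$ may depend on $\alpha$ only. From now on, $o(1)$ refers to $p\to\infty$ with $\eps$ fixed.

\section{Entropy on the scale of $\log p$}\label{sec:entropy}

To discard factors $p^{o(1)}$ we fix a nonprincipal ultrafilter on the primes, as in Hrushovski's theory of coarse dimension \cite{Hru}. Objects may depend on $p$, and all limits are taken along the ultrafilter. Our constants will not depend on the ultrafilter.

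A \emph{source} $X$ consists, for each $p$, of an $\FF_p$-valued random variable together with a finitely valued random variable, its \emph{side information}. The \emph{fibres} of $X$ are its conditional distributions given the side information. We write $(X\mid V)$ for the source obtained by adding $V$ to the side information.

Throughout, entropy $H$ and mutual information $I$ are conditioned on the side information of all sources involved, divided by $\log p$, and then passed to the limit. The Shannon inequalities remain valid, and $0\le H(X)\le1$. Put $\Delta(X):=1-H(X)$.

An average $\EE_w$ over a parameter is taken before the limit, so a bound valid for every choice $w=w(p)$ is valid on average. Conversely, we may \emph{select} $w=w(p)$ at which a given bounded quantity is at most its average. By Markov's inequality, we may simultaneously make a nonnegative quantity of average $0$ vanish. We also use the diagonal principle: limit statements that hold for each fixed $u$ still hold if $u=u(p)$ tends to infinity slowly enough.

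Given sources $X$ and $Y$, take independent copies of them (even if $X=Y$), and define
\[
X\oplus Y:=X+Y,\qquad X\ominus Y:=X-Y,\qquad X\wedge Y:=(X\mid X-Y),
\]
\[
[Y:X]:=H(X\oplus Y)-H(X)=I(Y;X+Y).
\]
One can think of $X\wedge Y$ as an intersection, and of $[Y:X]$ as the entropy of $Y$ modulo $X$. We write $X^{*m}$ for the sum of $m$ independent copies of $X$, and $\xi X$ for the dilate by $\xi\in\FF_p^*$. By the chain rule,
\begin{equation}\label{eq:modular}
H(X\wedge Y)=H(X)+H(Y)-H(X\ominus Y).
\end{equation}
The following facts are standard; part (a) goes back to Kaimanovich and Vershik \cite{KV}.

\begin{lemma}\label{lem:basic}
Let $X,Y,Z$ be sources.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $[Y:X\oplus Z]\le[Y:X]$ and $[Y\oplus Z:X]\le[Y:X]+[Z:X]$.
\item $[Z:X]\le[Z:Y]+[Y:X]$.
\item Adding side information to $X$ cannot decrease $[Y:X]$ or increase $[X:Y]$.
\item $[Z:X\wedge Y]\le[Z:X]+[Z:Y]$ and $[X\wedge Y:Z]\le\min([X:Z],[Y:Z])$.
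\end{enumerate}
\end{lemma}

\begin{proof}
The first inequality is data processing. The second follows from it and the identity $[Y\oplus Z:X]=[Z:X\oplus Y]+[Y:X]$. So does (b), since $[Z:X]\le[Y\oplus Z:X]$. For (c), note that $[Y:(X\mid V)]=I(Y;X+Y,V)$ and $[(X\mid V):Y]=H(X+Y\mid V)-H(Y)$.

For (d), we have $[Z:X\wedge Y]=I(Z;X+Z,Y+Z)$, and $X+Z$, $Y+Z$ are independent given $Z$. The last inequality follows from (c), because $X$ and $Y$ differ by a constant once $X-Y$ is known.
\end{proof}

Define
\[
D(X,Y):=[X:Y]+[Y:X],\qquad d(X):=[X:X].
\]
By (b), $D$ satisfies the triangle inequality and $d(X)\le D(X,Y)$ for every $Y$. Moreover, each of $H(X)$, $[Z:X]$ and $[X:Z]$ changes by at most $D(X,Y)$ when $X$ is replaced by $Y$.

\subsection*{Invariant sources and subgroups}

Let $\cL(X)$ be the law of the random fibre of $X$. We call $X$ \emph{invariant} if, for each fixed $\lambda\in\QQ^*$, the total variation distance between $\cL(\lambda X)$ and $\cL(X)$ is $o(1)$. Our quantities are averages of bounded functions of independent fibres. They are therefore unchanged when any one copy of an invariant source is dilated by a fixed rational. In particular, for invariant $X$,
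\[
H(X\oplus X)=H(X)+d(X),\qquad H(X\wedge X)=H(X)-d(X).
\]
Dilation and the operations $\oplus,\ominus,\wedge$ preserve invariance.

Let $\Phi_u$ be the set of integers $\prod_{q\le u}q^{e_q}$, where $q$ runs over primes and $0\le e_q\le u$. Let $u\to\infty$ so slowly that $\max\Phi_u=p^{o(1)}$, and let $\nu$ be uniform on $\pm\Phi_u$. For fixed $\lambda\in\QQ^*$, the laws of $\lambda\nu$ and $\nu$ are $o(1)$ apart. Hence the \emph{symmetrization} $\widehat X:=(\nu X\mid\nu)$ of any source $X$ is invariant, and $H(\widehat X)=H(X)$. If $Y$ is invariant and $u$ grows slowly enough in terms of $Y$, then $[Y:\widehat X]=[Y:X]$, and $\cL(\widehat Y)$ is within $o(1)$ of $\cL(Y)$.

A \emph{subgroup} is an invariant source $G$ with $d(G)=0$. For example, the symmetrization of the uniform distribution on an interval is a subgroup. By Lemma \ref{lem:basic}, if $G$ and $G'$ are subgroups, then so are $\xi G$, $G\oplus G'$ and $G\wedge G'$.

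Let $X$ be invariant, and let $\bX=(X_1,\dots,X_n)$ consist of independent copies of $X$. A source is \emph{derived from $X$ with complexity $n$} if it has the form
\[
Z=\bigl(\ell_0(\bX)\mid \ell_1(\bX),\dots,\ell_s(\bX)\bigr),
\]
where $s\ge0$ and $\ell_0,\dots,\ell_s$ are fixed, linearly independent, rational linear forms. The construction commutes with dilation, so $Z$ is invariant. A source derived from $Z$ is also derived from $X$, and the complexities multiply.

\begin{lemma}\label{lem:derived}
If $Z$ is derived from $X$ with complexity $n$, then for every source $Y$,
\[
[Y:X^{*n}]\le[Y:Z]\le n[Y:X],\qquad [Z:Y]\le n[X:Y].
\]
In particular, $D(X,Z)\le 2n\,d(X)$.
\end{lemma}

\begin{proof}
By invariance, $\ell_0(\bX)$ may be replaced by $X^{*m}$ for some $1\le m\le n$. The first and third inequalities now follow from Lemma \ref{lem:basic}(a),(c). For the second, choose $v\in\QQ^n$ with $\ell_0(v)=1$ and $\ell_i(v)=0$ for $i\ge1$. The tuple $(\ell_0(\bX)+Y,\ell_1(\bX),\dots,\ell_s(\bX))$ is a function of $\bX+Yv$. Hence
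\[
[Y:Z]\le I(Y;\bX+Yv)\le\sum_{i=1}^n I(Y;X_i+v_iY)\le n[Y:X].\qedhere
\]
\end{proof}

\section{Facet sums of a cube produce subgroups}\label{sec:cube}

We begin with two known tools, in the forms that we need. The first is a case of the fibring inequality \cite{GMT,GGMT}. For independent copies $X_1,\dots,X_m$ of an invariant source $X$, put $X_{m,1}:=X^{*m}$ and
\[
X_{m,j}:=(X_j\mid X_1+\dots+X_m,\,X_2,\dots,X_{j-1})\qquad(2\le j\le m).
\]
These are derived from $X$ with complexity $m$, and the chain rule gives $\sum_jH(X_{m,j})=mH(X)$. Define
\[
E_m:=m\,d(X)-\sum_{j=1}^m d(X_{m,j}).
\]

\begin{lemma}\label{lem:fibring}
Let $\bX,\bX'$ be independent $m$-tuples of independent copies of $X$. Let $U$ be the sum of the entries of $\bX$, and let $S$ be the sum of all $2m$ entries. Then
\[
E_m\ge I(U;\bX+\bX'\mid S)\ge0.
\]
\end{lemma}

\begin{proof}
Put $\bY=\bX+\bX'$, $\ell_1(x)=\sum_i x_i$, and $\ell_j(x)=x_j$ for $j\ge2$. Then
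\begin{align*}
\sum_jH(X_{m,j}\oplus X_{m,j})&=\sum_jH\bigl(\ell_j(\bY)\mid \ell_{<j}(\bX),\ell_{<j}(\bX')\bigr)\\
&\le H(S)+\sum_{j\ge2}H\bigl(\ell_j(\bY)\mid \ell_{<j}(\bY),U\bigr)=H(\bY)-I(U;\bY\mid S).
\end{align*}
Now subtract $mH(X)$, using $H(\bY)=mH(X)+m\,d(X)$.
\end{proof}

The second is Tao's entropic Balog--Szemer\'edi--Gowers lemma \cite{Tao}. It matters here that the conditioning does not depend on $\lambda$.

\begin{lemma}\label{lem:bsg}
Let $A,B$ be possibly dependent random variables in $\FF_p$. For a value $w=(a,b)$ of $(A,B)$, let $A_w$ have the law of $A$ given $B=b$, and let $B_w$ have the law of $B$ given $A=a$. Then for every $\lambda\ne0$,
\[
\EE_w\,D(A_w,\lambda B_w)\le 6H(A+\lambda B)-3H(A)-3H(B)+8I(A;B).
\]
The same holds conditionally on any further random variable.
\end{lemma}

\begin{proof}
Given $w$, sample $A'$ and $B'$ independently from $A_w$ and $B_w$. Each of the tuples $(A'+\lambda B,\,A+\lambda B,\,A+\lambda B')$ and $(A',B')$ determines $A'+\lambda B'$. Together they determine $(A,B,A',B')$, which has entropy $2H(A)+2H(B)-3I(A;B)$. By submodularity,
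\[
H(A'+\lambda B')\le 3H(A+\lambda B)-H(A)-H(B)+3I(A;B).
\]
Finally, $\EE_wD(A_w,\lambda B_w)=2H(A'+\lambda B'\mid A,B)-H(A\mid B)-H(B\mid A)$.
\end{proof}

A \emph{decomposition} of a source $Z$ is a family $Z_w$, indexed by a random parameter, such that $Z_w$ is invariant for every choice $w=w(p)$ and $\EE_w\cL(Z_w)$ is within $o(1)$ of $\cL(Z)$. The averages of $H(Z_w)$, $[Y:Z_w]$ and $[Z_w:Y]$ are then $H(Z)$, $[Y:Z]$ and $[Z:Y]$. The next lemma is the heart of this section.

\begin{lemma}\label{lem:cube}
Fix an integer $r\ge1$, and put $t=2^r$ and $n=2^{t-1}$. Let $X$ be invariant, $T=X^{*n}$ and $V=T\wedge T$. There is a source $Z$, derived from $X$ with complexity $2n$, such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $|H(Z)-H(T)|\le d(T)+E_n$;
\item $[Y:Z]\le[Y:V]+E_n$ for every source $Y$;
\item $Z$ has a decomposition with $\EE_w\,d(Z_w)\le 18\,d(T)/r+4tE_n$.
\end{enumerate}
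\end{lemma}

\begin{proof}
Take independent copies $X_\omega$ of $X$ for $\omega\in\{0,1\}^t$. Let $S$ be their sum, and let $U_i$ be the sum over the facet $\omega_i=1$. For $l\ne i$, the variable $U_l$ is a function of the sums along the edges in direction $i$. So Lemma \ref{lem:fibring} gives
\begin{equation}\label{eq:facets}
I\bigl(U_i;(U_l)_{l\ne i}\mid S\bigr)\le E_n.
\end{equation}
For $1\le j\le t$, let $\sigma_j$ be the supremum of $H(\mu_1U_1+\dots+\mu_jU_j\mid S)$ over fixed $\mu_1,\dots,\mu_j\in\QQ^*$. By invariance, $(\mu_1U_1\mid S)$ may be replaced by $V$, so $\sigma_1=H(T)-d(T)$. Also, any rational linear form in the $2n$ variables $X_\omega$ has entropy at most $H(X^{*2n})$, again by invariance. Hence $\sigma_t\le H(T)+d(T)$, and some $j\in\{1,2,4,\dots,t/2\}$ satisfies $\sigma_{2j}-\sigma_j\le2d(T)/r$.

Choose $\mu_1,\dots,\mu_j$ within $d(T)/r$ of the supremum $\sigma_j$. (If $d(T)=0$, take $j=1$, where the supremum is attained.) Define
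\[
A=\sum_{i\le j}\mu_iU_i,\qquad B=\sum_{i\le j}\mu_iU_{j+i},\qquad Z=(A\mid B,S).
\]
By \eqref{eq:facets},
\[
H(T)-d(T)-E_n\le H(U_1\mid U_2,\dots,U_t,S)\le H(Z)\le H(T)+d(T),
\]
which is (i). For (ii), reveal $U_2,\dots,U_t$ and use Lemma \ref{lem:basic}(c):
\begin{align*}
[Y:Z]&\le H(\mu_1U_1+Y\mid U_2,\dots,U_t,S)-H(U_1\mid U_2,\dots,U_t,S)\\
&\le H(\mu_1U_1+Y\mid S)-H(U_1\mid S)+E_n=[Y:V]+E_n.
\end{align*}

For (iii), note that $H(A\mid S)=H(B\mid S)$ by symmetry, and that $I(A;B\mid S)\le jE_n\le tE_n/2$ by \eqref{eq:facets} and the chain rule. For each fixed $\lambda\in\QQ^*$,
\[
H(A+\lambda B\mid S)\le\sigma_{2j}\le H(A\mid S)+3d(T)/r.
\]
Apply Lemma \ref{lem:bsg} conditionally on $S$ and the side information, including their values in $w$. It gives
\[
\EE_wD(A_w,\lambda B_w)\le18\,d(T)/r+4tE_n\qquad\text{for each fixed }\lambda\in\QQ^*.
\]
If we symmetrize slowly enough, the same bound holds for $\EE_wD(\widehat A_w,\widehat B_w)$. The $A_w$ are the fibres of the invariant source $Z$, so the sources $Z_w:=\widehat A_w$ form a decomposition of $Z$. Since $d(Z_w)\le D(\widehat A_w,\widehat B_w)$, we are done.
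\end{proof}

We draw two consequences, one for small doubling and one for moderate doubling.

\begin{proposition}\label{prop:small}
There is an absolute constant $C_0\ge1$ such that every invariant source $X$ satisfies $D(X,G)\le C_0\,d(X)$ for some subgroup $G$.
\end{proposition}

\begin{proof}
Take $r=100$ in Lemma \ref{lem:cube}, and put $\eta=1/(100tn)$ and $d=d(X)$. We claim that there is an invariant $X'$ with
\[
d(X')\le(1-\eta)d,\qquad D(X,X')\le8nd.
\]
If some $X_{n,j}$ has $d(X_{n,j})\le(1-\eta)d$, it will do, by Lemma \ref{lem:derived}. Otherwise $E_n\le n\eta d$, and $E_n\ge0$ gives $d(T)\le(1+n\eta)d$. Lemma \ref{lem:cube} then yields $\EE_wd(Z_w)\le d/4$, while $\EE_wD(X,Z_w)=D(X,Z)\le4nd$. Select $w$ with $d(Z_w)+D(X,Z_w)/(16n)\le d/2$, and take $X'=Z_w$.

Iterating the claim gives invariant sources $X^{(u)}$ with $d(X^{(u)})\le(1-\eta)^ud$ and $D(X,X^{(u)})\le8nd/\eta$. Let $u\to\infty$ slowly enough to preserve these bounds and the invariance under each of the countably many rationals. The resulting source is the required subgroup.
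\end{proof}

\begin{proposition}\label{prop:moderate}
For $0<\theta,\delta<1$ there are $c>0$ and an integer $L$ with the following property. Let $\phi$ be either $H-h_0$ or $h_0-H$, where $h_0$ is a real number. Let $X$ be invariant, with $\phi(X)>0$ and $d(X)\le(1-\theta)\phi(X)$. Then there are a number $\psi\ge c\,\phi(X)$, a source $Z$ derived from $X$ with complexity $L$, and a decomposition of $Z$ such that
\[
\theta\psi/2\le\phi(Z)\le3\psi,\qquad \EE_w\,d(Z_w)\le\delta\psi.
\]
If $\phi=H-h_0$, then in addition $d(Z)\le\phi(Z)-\theta^2\psi/2$.
\end{proposition}

\begin{proof}
Take $r=\lceil36/\delta\rceil$ in Lemma \ref{lem:cube}, and define $\eta$ by $3n\eta=\frac{\delta\theta^2}{8t}(\theta/2)^t$. Put $\rho=d(X)/\phi(X)$ and $e(Y)=d(Y)-\rho\,\phi(Y)$.

Suppose that some $X'$, derived from $X$ with complexity $2n$, has $e(X')<-\eta\phi(X)$. Then $\phi(X')>\eta\phi(X)$, while $\phi(X')\le\phi(X)+4nd(X)\le5n\phi(X)$ by Lemma \ref{lem:derived}. Hence $d(X')/\phi(X')<\rho-\eta/(5n)$. We replace $X$ by $X'$ and update $\rho$ and $e$. This can happen at most $5n/\eta$ times, so it affects only the values of $c$ and $L$. We may therefore assume that
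\begin{equation}\label{eq:minimal}
e(X')\ge-\eta\phi(X)\quad\text{for all $X'$ derived from $X$ with complexity $2n$.}
\end{equation}

Put $\tau=3n\eta\phi(X)$. Since $\sum_je(X_{m,j})=-E_m\le0$, condition \eqref{eq:minimal} gives
\[
E_m\le m\eta\phi(X)\le\tau,\qquad e(X^{*m})\le m\eta\phi(X)\le\tau\qquad(m\le n).
\]
Lemma \ref{lem:fibring} for $T$, with $m=2$, gives $e(V)\le2e(T)-e(X^{*2n})\le\tau$ as well. Any $Y$ with $e(Y)\le\tau$ and $\phi(Y)\ge0$ satisfies
\begin{equation}\label{eq:propagate}
\phi(Y)-d(Y)\ge\theta\phi(Y)-\tau.
\end{equation}
As $\phi(Y\oplus Y)\ge\phi(Y)-d(Y)$, induction shows that $\phi(X^{*2^s})\ge(\theta/2)^s\phi(X)$ for $s\le t-1$. Thus $\psi:=\phi(T)$ satisfies
\[
\psi\ge(\theta/2)^t\phi(X),\qquad \tau\le\frac{\delta\theta^2}{8t}\psi,\qquad d(T)\le(1-\theta)\psi+\tau\le\psi.
\]
Let $Z$ be given by Lemma \ref{lem:cube}. By (i), $\theta\psi-2\tau\le\phi(Z)\le2\psi+\tau$. By (iii), $\EE_wd(Z_w)\le18\psi/r+4t\tau\le\delta\psi$. This proves the first assertion.

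Now let $\phi=H-h_0$. Applying (ii) with $Y=Z$ and with $Y=V$, we obtain
\[
\phi(Z)-d(Z)\ge\phi(Z)-[Z:V]-\tau=\phi(V)-[V:Z]-\tau\ge\phi(V)-d(V)-2\tau.
\]
Here $\phi(V)=\psi-d(T)\ge\theta\psi-\tau\ge0$. By \eqref{eq:propagate}, the right-hand side is therefore at least $\theta^2\psi-4\tau\ge\theta^2\psi/2$.
\end{proof}

\section{A nearly linear growth theorem}\label{sec:growth}

We can now show that subgroups are the only obstruction to rapid growth.

\begin{theorem}\label{thm:growth}
For every $0<\alpha<1$ there is a constant $C$ with the following property. Let $K\ge2$ be fixed, and let $P$ be a source. Let $R$ be $P$ multiplied by a uniformly random sign, which is added to the side information. Suppose that $R$ is invariant, and that
\[
[R:G]\ge\Delta(G)/K\qquad\text{for every subgroup $G$ with }\Delta(G)>K^{-2}.
\]
Then $\Delta(P^{*j})\le CK^{-2}$ for some $j\le CK^{1+4\alpha}$.
\end{theorem}

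\subsection*{Proof of Theorem \ref{thm:growth}}

Define $\theta\in(0,1)$ by $(2-\theta)^{1+\alpha}=2$, and put $\gamma=\theta^2/12$. We first add up enough copies of $R$ to replace the factor $1/K$ in the hypothesis by the constant $\gamma$.

\begin{lemma}\label{lem:boost}
There is $m\ll K^{1+\alpha}$ such that every subgroup $G$ satisfies
\[
[R^{*m}:G]-\gamma\Delta(G)\ge-\gamma K^{-2}.
\]
\end{lemma}

\begin{proof}
Take $c,L$ from Proposition \ref{prop:moderate} with $\delta=\theta^2/(16C_0)$. Let $s$ be least with $(2-\theta)^s\ge K$, and put $m=L2^s\le2LK^{1+\alpha}$. Write $Y=R^{*m}$ and $\Psi(G)=[Y:G]-\gamma\Delta(G)$. If the lemma fails, there is a subgroup $G_0$ with
\begin{equation}\label{eq:G0}
\Psi(G_0)<-\gamma K^{-2},\qquad \Psi(G_0)<\inf_G\Psi(G)+c\theta^2K^{-3}/8.
\end{equation}
In particular, $\Delta(G_0)>K^{-2}$ and $[Y:G_0]<\Delta(G_0)$.

Put $\phi=H-H(G_0)$ and $X_i=R^{*2^i}\oplus G_0$. Extra copies of $G_0$ do not change the entropy of a sum that already contains one. Hence $\phi(X_{i+1})=\phi(X_i)+d(X_i)$. Moreover,
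\[
\phi(X_0)\ge\Delta(G_0)/K>K^{-3},\qquad \phi(X_s)\le[Y:G_0]<\Delta(G_0).
\]
By the choice of $s$, some $i<s$ satisfies $d(X_i)\le(1-\theta)\phi(X_i)$. Apply Proposition \ref{prop:moderate} to $X_i$, obtaining $Z$ and $\psi\ge cK^{-3}$. With $Y_0=Y\oplus G_0$, Lemmas \ref{lem:basic} and \ref{lem:derived} give
\[
[Z:Y_0]=[Z:Y\oplus G_0^{*L}]\le[Z:X_i^{*L}]\le d(Z)\le\phi(Z)-\theta^2\psi/2.
\]
So the function $f(\cdot)=[\,\cdot:Y_0]-(1-\gamma)\phi(\cdot)$ satisfies $f(Z)\le3\gamma\psi-\theta^2\psi/2=-\theta^2\psi/4$. Select $w$ with $f(Z_w)+2C_0d(Z_w)\le-\theta^2\psi/8$. Proposition \ref{prop:small}, applied to $Z_w$, gives a subgroup $G$ with $f(G)\le-\theta^2\psi/8$.

Finally, let $G_1=G\oplus G_0$. Then
\[
[Y:G_1]=[Y:G_0]+[G:Y_0]-\phi(G_1),\qquad \Delta(G_1)=\Delta(G_0)-\phi(G_1).
\]
Since $\phi(G_1)\ge\phi(G)$, we get $\Psi(G_1)\le\Psi(G_0)+f(G)$. This contradicts \eqref{eq:G0}.
\end{proof}

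The next two lemmas take us from subgroups to arbitrary sources.

\begin{lemma}\label{lem:dual}
There is $C_1=C_1(\alpha)\ge1$ such that, if $X$ is invariant, $\Delta(X)\ge C_1K^{-2}$ and $\Delta(X\ominus X)\ge\theta\Delta(X)$, then
\[
[R:X]\gg K^{-1-\alpha}\Delta(X).
\]
\end{lemma}

\begin{proof}
We have $d(X)\le(1-\theta)\Delta(X)$. Apply Proposition \ref{prop:moderate} with $\phi=\Delta$ and $\delta=\gamma\theta/(8C_0)$, now writing $c,L$ for the constants it provides. With $m$ and $\Psi$ as above, Lemmas \ref{lem:derived} and \ref{lem:basic}(a) give $\Psi(Z)\le Lm[R:X]-\gamma\theta\psi/2$. Select $w$ at which $\Psi(Z_w)+2C_0d(Z_w)$ is at most its average, and apply Proposition \ref{prop:small}. We obtain a subgroup $G$ with
\[
-\gamma K^{-2}\le\Psi(G)\le Lm[R:X]-\gamma\theta c\,\Delta(X)/4.
\]
The lemma follows with $C_1=\max(1,8/(c\theta))$.
\end{proof}

\begin{lemma}\label{lem:descent}
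For every source $X$ with $\Delta(X)>0$ there is a source $X'$, invariant if $X$ is, such that $\Delta(X')\ge\Delta(X)$, $\Delta(X'\ominus X')\ge\theta\Delta(X')$, and
\[
\frac{[Y:X']}{\Delta(X')^{1+\alpha}}\le\frac{[Y:X]}{\Delta(X)^{1+\alpha}}\qquad\text{for every source }Y.
\]
\end{lemma}

\begin{proof}
As long as $\Delta(X\ominus X)<\theta\Delta(X)$, replace $X$ by $X\wedge X$. By \eqref{eq:modular}, each step multiplies $\Delta$ by at least $2-\theta$, so the process stops. By Lemma \ref{lem:basic}(d), each step multiplies $[Y:X]$ by at most $2=(2-\theta)^{1+\alpha}$.
\end{proof}

Now let $X$ be any source with $\Delta(X)\ge C_1K^{-2}/\theta$. Take $X'$ from Lemma \ref{lem:descent}, and put $X''=X'\ominus X'$. Both $[P:X'']$ and $[-P:X'']$ are at most $[P:X']$, so
\[
[R:X'']\le[P:X'],\qquad \Delta(X'')\ge\theta\Delta(X').
\]
Symmetrize $X''$ slowly, which changes neither $[R:X'']$ nor $\Delta(X'')$, and apply Lemma \ref{lem:descent} once more. The resulting source $X'''$ satisfies the hypotheses of Lemma \ref{lem:dual}. Therefore
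\[
\frac{[P:X]}{\Delta(X)^{1+\alpha}}\ge\theta^{1+\alpha}\frac{[R:X''']}{\Delta(X''')^{1+\alpha}}\gg K^{-1-\alpha},
\]
and so $[P:X]\gg K^{-1-3\alpha}\Delta(X)$.

Apply this to $X=P^{*j}$, noting that $\Delta(P^{*(j+1)})=\Delta(P^{*j})-[P:P^{*j}]$. After $O(K^{1+3\alpha}\log K)$ steps, $\Delta(P^{*j})$ must have dropped below $C_1K^{-2}/\theta$. \qed

\section{Inverses escape from subgroups}\label{sec:escape}

Fix $0<\beta<1/4$, and put $N=\lfloor p^\beta\rfloor$. Let $Q=1/q$, where $q$ is a uniformly random prime in $(N/2,N]$, so that $H(Q)=\beta$. In averages, $a,a_1,a_2,\dots$ are uniform on $[N^4]$ and $b$ is uniform on $[N^3]$, all independently. For a subgroup $G$, define
\[
\Lambda_s(G):=\EE\Bigl[\,Q\big/\textstyle\prod_{i\in J}a_i\ :\ G\Bigr],
\]
where the average is over $a_1,\dots,a_s$ and a uniformly random subset $J\subseteq[s]$.

\begin{theorem}\label{thm:escape}
If $G$ is a subgroup with $\Delta(G)>2^{-s}$, then $\Lambda_s(G)\ge2^{-s}\beta$.
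\end{theorem}

\subsection*{Proof of Theorem \ref{thm:escape}}

For $a\in\FF_p^*$, consider the two subgroups
\[
G_a^-:=G\wedge a^{-1}G,\qquad G_a^+:=G\oplus aG.
\]
Flanders \cite{Fla} showed that, in a linear space of matrices over a large field, every member maps the kernel of a member of maximal rank into its image. The following is an analogue for the multiplication maps $a\colon G\to\FF_p/G$.

\begin{lemma}\label{lem:flanders}
We have $\EE_{a,b}\,[\,bG_a^-:G_a^+]=0$.
\end{lemma}

\begin{proof}
Let $a,a'\in\FF_p^*$ be distinct, and let $x,g,g'$ be independent copies of $G_a^-,G,G$. The variable $(a'-a)x+g+a'g'$ is a function of $x+g'$ and $-ax+g$, which are independent given $x$. By Lemma \ref{lem:basic}(d) and invariance,
\begin{equation}\label{eq:pencil}
[(a'-a)G_a^-:G_{a'}^+]\le[G_a^-:G]+[G_a^-:a^{-1}G]=0.
\end{equation}
Fix $t$, and take $a\in[N^4]$ and $b\in[N^3]$. Since $G_{a+jb}^+$ is invariant, \eqref{eq:pencil} gives $[\,bG_{a+ib}^-:G_{a+jb}^+]=0$ for distinct $i,j\in[t]$. Put $T_0=0$ and $T_j=T_{j-1}\oplus bG_{a+jb}^-$. Then $[T_{j-1}:G_{a+jb}^+]=0$, so Lemma \ref{lem:basic}(b) yields
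\[
[\,bG_{a+jb}^-:G_{a+jb}^+]\le[\,bG_{a+jb}^-:T_{j-1}]=H(T_j)-H(T_{j-1}).
\]
The sum over $j\in[t]$ is at most $1$. For random $a$ and $b$, the law of $(a+jb,b)$ is within $o(1)$ of that of $(a,b)$. The average in the lemma is therefore at most $1/t$, and $t$ is arbitrary.
\end{proof}

The arithmetic of inverses enters through the next lemma.

\begin{lemma}\label{lem:crt}
Let $t=\lceil2/\beta\rceil$, let $p$ be large, and let $q_0,\dots,q_t$ be distinct primes in $(N/2,N]$. Then every element of $\FF_p$ has the form $\sum_{i=1}^tb_i(1/q_i-1/q_0)$, with integers $|b_i|\le N^3$.
\end{lemma}

\begin{proof}
After dilating by $q_0$, we may work with the rationals $y_i=(q_0-q_i)/q_i$, which satisfy $|y_i|\le1$. Put $M=q_1\cdots q_t>p$, and let $0\le u<p$. By the Chinese remainder theorem, there are integers $0\le e_i<q_i$ and $z$ with $\sum_ie_iy_i=u/M+z$. Clearly $|z|\le tN+1$. Since $q_0-q_1=q_1y_1$,
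\[
(q_0-q_1)\frac uM=\sum_{i=1}^t(q_0-q_1)e_i\,y_i-zq_1\,y_1.
\]
The coefficient of each $y_i$ on the right is at most $N^3$ in absolute value. As $u$ varies, the left-hand side runs through all residues modulo $p$.
\end{proof}

To combine these lemmas we need to pass from entropy to sets. We use the following result of Green, Manners and Tao \cite[Proposition 1.2 with $C=4$]{GMT}. Let $\mathrm H$ denote unnormalized entropy, let $U_B$ be uniform on a set $B$, and write $\mathrm d(X,Y)=\mathrm H(X-Y)-\frac12\mathrm H(X)-\frac12\mathrm H(Y)$ for independent $X,Y$. For any finitely supported $X,Y$ in an abelian group, there is a finite nonempty set $B$ with
\begin{equation}\label{eq:gmt}
\mathrm d(U_B,Y)\le6\,\mathrm d(X,Y)+\log2,\qquad |B-B|\le4e^{12\,\mathrm d(X,Y)}|B|.
\end{equation}

\begin{lemma}\label{lem:separate}
Let $G^-,G^+$ be subgroups with $\EE_b\,[\,bG^-:G^+]=0$ and $\Delta(G^+)>0$. Then $[\xi Q:G^-]=\beta$ for every $\xi=\xi(p)\in\FF_p^*$.
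\end{lemma}

\begin{proof}
Select a fibre $X$ of $G^+$ with $D(X,G^+)=0$, so that $d(X)=0$. Applying \eqref{eq:gmt} with $Y=-X$, we obtain a set $B$ with $D(U_B,G^+)=0$ and $|B-B|\le p^{o(1)}|B|$. In particular, $|B|=p^{1-\Delta(G^+)+o(1)}$.

Suppose that the conclusion fails. By \eqref{eq:modular}, the source $F=\xi Q\wedge G^-$ then has entropy $h>0$. Also $[F:G^-]=0$, so Lemma \ref{lem:basic}(b) gives
\begin{equation}\label{eq:absorb}
\EE_b\,[\,bF:U_B]=0.
\end{equation}
Select a single fibre, still called $F$, which has entropy at least $h$ and satisfies \eqref{eq:absorb}. At most $p^{h/2}$ values of $F$ have probability greater than $p^{-h/2}$. The other values must therefore have total probability at least $h/2-o(1)$, and we condition $F$ on taking one of them. By Lemma \ref{lem:basic}(c), \eqref{eq:absorb} still holds. Now $F$ takes values of the form $\xi/q$, each with probability at most $p^{-h/2+o(1)}$.

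Let $F'$ be an independent copy of $F$. Entropy is at least minus the logarithm of the collision probability, so for each $b$,
\[
\mathrm H(bF+U_B)-\log|B|\ge-\log\PP\bigl(b(F-F')\in B-B\bigr).
\]
By \eqref{eq:absorb} and Jensen's inequality,
\[
\kappa:=\PP_{b,F,F'}\bigl(b(F-F')\in B-B\bigr)\ge p^{-o(1)}.
\]
Fix a value $\xi/q_0$ of $F'$ for which the conditional probability is at least $\kappa$. With probability at least $\kappa/2$ over $F$, we then have $b(F-\xi/q_0)\in B-B$ for at least $\kappa N^3/2$ values of $b\in[N^3]$. Since the atoms of $F$ are small, this happens for $t=\lceil2/\beta\rceil$ distinct values $\xi/q_1,\dots,\xi/q_t$ other than $\xi/q_0$.

Put $v_i=\xi(1/q_i-1/q_0)$ and $\mathcal B_i=\{b\in[N^3]:bv_i\in B-B\}$. By Ruzsa's covering lemma \cite{TV}, the integers in $[-N^3,N^3]$ are covered by at most $6/\kappa$ translates of $\mathcal B_i-\mathcal B_i$. Hence $\{bv_i:|b|\le N^3\}$ is covered by at most $6/\kappa$ translates of the sumset $2B-2B$. By Lemma \ref{lem:crt}, these $t$ progressions add up to $\FF_p$. The Pl\"unnecke--Ruzsa inequality \cite{TV} now gives
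\[
p\le(6/\kappa)^t\,|2tB-2tB|\le p^{o(1)}|B|,
\]
which contradicts $\Delta(G^+)>0$.
\end{proof}

We finish the proof of Theorem \ref{thm:escape} by induction on $s$. The case $s=0$ is vacuous. For $s\ge1$, the identity $[Y/a:G]=[Y:aG]$ gives
\[
2\Lambda_s(G)=\Lambda_{s-1}(G)+\EE_a\Lambda_{s-1}(aG).
\]
Using Lemma \ref{lem:flanders}, select $a$ with $\EE_b[\,bG_a^-:G_a^+]=0$ for which $\Lambda_{s-1}(aG)$ is at most its average. By Lemma \ref{lem:basic}(d), the subgroup $G'=aG_a^-=aG\wedge G$ satisfies
\[
\Lambda_{s-1}(G')\le2\Lambda_s(G).
\]
If $\Delta(G_a^+)>0$, then $\Lambda_{s-1}(G')=\beta$ by Lemma \ref{lem:separate}. If $\Delta(G_a^+)=0$, then \eqref{eq:modular} gives $\Delta(G')=2\Delta(G)>2^{-(s-1)}$, and the induction hypothesis applies to $G'$. In both cases $\Lambda_{s-1}(G')\ge2^{-(s-1)}\beta$, as required. \qed

\section{Proof of Theorem \ref{thm:main}: Covering every residue}\label{sec:proof}

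Fix $0<\alpha<1$. We will show that $k(\eps)\ll\eps^{-1-5\alpha}$, which suffices. Since $k$ is nonincreasing, we may assume that $\eps$ is small in terms of $\alpha$. Put
\[
s=\lceil5\log_2(1/\eps)\rceil,\qquad \beta=\frac{\eps}{20s},\qquad K=\frac{2(s+1)}{\beta}.
\]
Then $\eps^{-1}\le K\ll\eps^{-1}\log^2(1/\eps)$ and $K^{-2}>2^{-s}$.

\subsection*{Reaching $p^{1-O(\eps^2)}$ residues}

Take $q,a_1,\dots,a_s$ as in Section \ref{sec:escape}. Independently, let $i$ be uniform on $\{0,\dots,s\}$, and let $\nu$ be uniform on $\Phi_u$, where $u\to\infty$ slowly. Consider the source
\[
P=\Bigl(\frac1{\nu\,a_1\cdots a_i\,q}\ \Big|\ \nu,\,i,\,a_1,\dots,a_s\Bigr).
\]
Its denominator is a positive integer of size at most $p^{o(1)}N^{4s+1}\le p^{\eps/3}$. Multiplying $P$ by a random sign gives an invariant source $R$, because of the factor $\nu$.

Let $G$ be a subgroup with $\Delta(G)>K^{-2}$, and let $s'$ be least with $\Delta(G)>2^{-s'}$. Then $s'\le s$ and $2^{-s'}\ge\Delta(G)/2$. The quantity $\Lambda_{s'}(G)$ is a convex combination of the nonnegative numbers $\EE[Q/(a_1\cdots a_i):G]$ with $0\le i\le s$, so it is at most their sum. We apply this observation and Theorem \ref{thm:escape} to each of the subgroups $\pm\nu G$, and obtain
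\[
[R:G]\ge\frac1{s+1}\,\EE\,\Lambda_{s'}(\pm\nu G)\ge\frac{\beta\,\Delta(G)}{2(s+1)}=\frac{\Delta(G)}K.
\]
Theorem \ref{thm:growth} now gives $\Delta(P^{*j})\le CK^{-2}\le C\eps^2$ for some $j\ll K^{1+4\alpha}\ll\eps^{-1-5\alpha}$.

Let $\mathcal A$ be the set of inverses of the positive integers up to $p^{\eps/3}$, and let $\mathcal X$ be its $j$-fold sumset. Since $P^{*j}$ takes values in $\mathcal X$, we have
\[
|\mathcal X|\ge p^{1-C\eps^2-o(1)},\qquad\text{and hence}\qquad|\mathcal X|^3|\mathcal A|>p^3.
\]

\subsection*{Reaching all residues}

For $\xi\ne0$, the Cauchy--Schwarz inequality and Parseval's identity give the usual bilinear estimate
\[
\Bigl|\sum_{z\in\mathcal X}\sum_{v\in\mathcal A}e^{2\pi i\xi zv/p}\Bigr|\le\sqrt{p|\mathcal X||\mathcal A|}.
\]
By Fourier inversion and Parseval's identity, for every $h\in\FF_p$ the number of solutions of $x+y+zv=h$ with $x,y,z\in\mathcal X$ and $v\in\mathcal A$ is at least
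\[
\frac{|\mathcal X|^3|\mathcal A|}p-|\mathcal X|\sqrt{p|\mathcal X||\mathcal A|}>0.
\]
So every residue is a sum of $m=3j$ inverses of positive integers up to $p^{2\eps/3}$, possibly with repetitions.

\subsection*{Making the denominators distinct}

Put $M=4^m$. Given $h$, write $Mh=1/x_1+\dots+1/x_m$ in $\FF_p$ as above, so that $h=\sum_l1/(Mx_l)$. For each of the $2m$ values $e=2^i$ with $0\le i<2m$, we have
\[
\frac1{Mx}=\frac1{(M+e)x}+\frac1{(M+M^2/e)x},
\]
and the $4m$ multipliers $M+e$, $M+M^2/e$ are all different. Split the $m$ terms one at a time. At each step fewer than $2m$ denominators have been used, and each of them rules out at most one value of $e$. We can therefore write $h$ as a sum of $2m$ inverses of distinct positive integers, all at most $(M+M^2)p^{2\eps/3}\le p^\eps$.

We have shown that, for some $k\ll\eps^{-1-5\alpha}$ independent of the ultrafilter, the set of primes for which $k$ terms suffice belongs to every nonprincipal ultrafilter. This set therefore contains all but finitely many primes, and Theorem \ref{thm:main} follows. \qed

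\section{Concluding remarks}\label{sec:conclusion}

Theorem \ref{thm:main} leaves open whether $k(\eps)\ll1/\eps$. The arithmetic part of our proof costs only a factor $\log^2(1/\eps)$. The larger loss is in Theorem \ref{thm:growth}, whose constant grows very quickly as $\alpha\to0$. A version of that theorem with $j\le K(\log K)^{O(1)}$ would give $k(\eps)\le\eps^{-1}(\log(1/\eps))^{O(1)}$. We also have no explicit bound on how large $p$ must be in terms of $\eps$.

One can ask the same question for the reciprocal powers $1/x^r$ studied by Croot \cite{Croot}, where counting again forces at least $1/\eps$ terms. Sections \ref{sec:entropy}--\ref{sec:growth} make no reference to inverses. Lemma \ref{lem:flanders}, however, uses the additive structure of the multipliers $a$, and it would have to be extended to the multipliers $a^r$. We expect that $\eps^{-1-o(1)}$ terms suffice for every fixed $r$.

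\begin{thebibliography}{99}

\bibitem{BG} J. Bourgain and M. Z. Garaev, \emph{Sumsets of reciprocals in prime fields and multilinear Kloosterman sums}, Izv. Math. \textbf{78} (2014), 656--707.

\bibitem{Croot} E. Croot, \emph{Sums of the form $1/x_1^k+\dots+1/x_n^k$ modulo a prime}, Integers \textbf{4} (2004); arXiv:math/0403360.

\bibitem{EG} P. Erd\H{o}s and R. L. Graham, \emph{Old and New Problems and Results in Combinatorial Number Theory}, Universit\'e de Gen\`eve, 1980.

\bibitem{Fla} H. Flanders, \emph{On spaces of linear transformations with bounded rank}, J. London Math. Soc. \textbf{37} (1962), 10--16.

\bibitem{Gli} A. A. Glibichuk, \emph{Combinatorial properties of sets of residues modulo a prime and the Erd\H{o}s--Graham problem}, Mat. Zametki \textbf{79} (2006), 384--395.

\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{On a conjecture of Marton}, Ann. of Math. \textbf{201} (2025), 515--549.

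\bibitem{GGMT2} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{Marton's conjecture in abelian groups with bounded torsion}, arXiv:2404.02244.

\bibitem{GMT} B. Green, F. Manners and T. Tao, \emph{Sumsets and entropy revisited}, Random Structures Algorithms \textbf{66} (2025); arXiv:2306.13403.

\bibitem{Hru} E. Hrushovski, \emph{On pseudo-finite dimensions}, Notre Dame J. Form. Log. \textbf{54} (2013), 463--495.

\bibitem{KV} V. A. Kaimanovich and A. M. Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. \textbf{11} (1983), 457--490.

\bibitem{Kar} A. A. Karatsuba, \emph{Fractional parts of functions of a special form}, Izv. Ross. Akad. Nauk Ser. Mat. \textbf{59} (1995), 61--80.

\bibitem{Shp} I. E. Shparlinski, \emph{On a question of Erd\H{o}s and Graham}, Arch. Math. \textbf{78} (2002), 445--448.

\bibitem{Tao} T. Tao, \emph{Sumset and inverse sumset theory for Shannon entropy}, Combin. Probab. Comput. \textbf{19} (2010), 603--639.

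\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
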